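\documentclass[12pt]{amsart}
\usepackage{amssymb,latexsym}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{maintheorem}[theorem]{Main Theorem}

\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}

\def\ZZ{\mathbb{Z}}
\def\CC{\mathbb{C}}
\def\QQ{\mathbb{Q}}
\def\OO{\mathcal{O}}
\def\PP{\mathcal{P}}
\def\TT{\mathcal{T}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ev}{ev}

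\addtocounter{section}{-1}

\begin{document}

\title{Anick's Conjecture up to One Relation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\tableofcontents

\section{Introduction}

We study how small a quadratic algebra with $n$ generators and $d$ relations can be. The answer predicted by Anick is established here up to an error of essentially one relation, and exactly for all but $O(n^{2/3})$ values of $d$. The ground field has characteristic zero throughout.

Our starting point is the following old question.

\begin{problem}
\label{prob:minimal}
Find the least possible dimension $h_k(n,d)$ of the $k$-th graded component of an associative algebra with $n$ generators of degree $1$ and $d$ homogeneous relations of degree $2$.
\end{problem}

Expand $(1-nt+dt^2)^{-1}$ as a power series, and replace by zero all coefficients from the first non-positive one onwards. Denote the resulting coefficients by $g_k(n,d)$. The Golod--Shafarevich theorem \cite{GS,PP} says that $h_k(n,d)\ge g_k(n,d)$.

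\begin{conjecture}[Anick \cite{An}]
\label{conj:anick}
One has $h_k(n,d)=g_k(n,d)$ for all $k$ and all $0\le d\le n^2$.
\end{conjecture}

Anick proved this for $d\le n^2/4$, for $d\ge n^2/2$, and for $k\le 3$. Iyudu and Shkarin \cite{IS1} extended the second range to $d\ge 4(n^2+n)/9$. About $7n^2/36$ values of $d$ lie between these ranges. Most of the work on them has dealt with the following part of the question.

\begin{problem}
\label{prob:nilpotent}
For $k\ge 2$, find the least number $\delta(n,k)$ of quadratic relations in $n$ generators that can make the $k$-th component vanish.
\end{problem}

The conjecture predicts $\delta(n,k)=\lceil \varphi_kn^2\rceil$, where
$$\varphi_k=\frac{1}{4\cos^2(\pi/(k+1))}\ .$$
Wisliceny \cite{W} constructed finite-dimensional algebras with about $(n^2+2n)/4$ relations, and this number was lowered to about $(n^2+n)/4$ in \cite{IS2}. The predicted value of $\delta(n,5)$ was confirmed in \cite{IS3}. For general $k$, the best published estimate known to us is that of \cite{IS4}:
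$$\delta(n,k)\le \varphi_kn^2+\tfrac12(1+\varphi_k)n+\tfrac14\ .$$
The same paper settles the case $k=4$ when $n$ is a Fibonacci number.

We replace this error of order $n$ by a single relation. Main Theorem \ref{th:main} asserts that
$$g_k(n,d)\le h_k(n,d)\le g_k(n,d-1)$$
for all $n,d,k$, and that $h_k(n,d)=g_k(n,d)$ as soon as $d+1+\frac1{d-1}\le\varphi_kn^2$. Consequently $\delta(n,k)$ is always $\lceil\varphi_kn^2\rceil$ or $\lceil\varphi_kn^2\rceil+1$, and for each $n$ Conjecture \ref{conj:anick} holds for all but at most $15n^{2/3}$ values of $d$. In degree $4$ we remove the error (Main Theorem \ref{th:four}), which gives the conjecture for all $d\ge n^2/3$.

We do not prove the whole conjecture. It is left undecided for the values of $d<n^2/3$ that lie very close to one of the numbers $\varphi_kn^2$ (see Corollary \ref{cor:exceptions}). Example \ref{ex:sharp} shows that the estimate responsible for the loss cannot be improved.

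Our strategy resembles in outline the one used by Berenstein and Zwicknagl \cite{BZ} to compute braided symmetric and exterior cubes. They regard the dual of a graded component as an intersection of shifted copies of a subspace of the tensor square. They then move this intersection into an auxiliary object, a weight space of a $U_q(gl_3)$-module, where a comparison of degrees forces transversality. The dimension comes out as the positive part of the expected one. Conjecture \ref{conj:anick} is a transversality statement of the same kind, for tensor powers of any length. To reach all lengths we need an auxiliary object which reproduces itself when a tensor factor is added. We use a vector bundle on an elliptic curve, and compare slopes instead of degrees in $q$. Adding a factor then becomes an operation on bundles which sends the slope $\mu$ to $n-d/\mu$, and we prove that it nearly preserves semistability.

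Several geometric ideas in the proof are due to others. Reading quadratic relations as sections on a product of elliptic curves goes back to \cite{ATV}. The Fourier transform and the symplectic form on moduli of sheaves are Mukai's \cite{Mu1,Mu2}. Decompositions of the shape found in Proposition \ref{pr:wall} appear in the semi-homogeneous presentations of Yanagida and Yoshioka \cite{YY}. They are also used in the study of the cohomology of general sheaves on abelian surfaces by Coskun, Nuer and Yoshioka \cite{CNY}. We give a direct proof of the case that we need. Lemma \ref{le:generation} is a form of the continuous global generation of Pareschi and Popa \cite{PaPo}.

\section{Definitions and notation}
\label{sect:definitions}

Let $V$ be a vector space of dimension $n$, let $R\subset V\otimes V$ be spanned by $d$ elements, and let $A=T(V)/\langle R\rangle$. The dual of the component $A_k$ is the space
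\begin{equation}
\label{eq:intersection}
A_k^*=\bigcap_{1\le i\le k-1}(V^*)^{\otimes i-1}\otimes R^\perp\otimes (V^*)^{\otimes k-1-i}\ ,
\end{equation}
which is the $k$-th braided power of $R^\perp$ in the terminology of \cite{BZ}.

The number $\dim A_k$ is the corank of a matrix whose entries are integral linear forms in the coefficients of the relations. Hence its minimum $h_k(n,d)$ is attained on a dense open set, and is the same for all fields of characteristic zero. It does not increase with $d$. From now on we work over $\CC$.

For real $D\ge 0$ define $a_k=a_k(D)$ by $\sum_k a_kt^k=(1-nt+Dt^2)^{-1}$. Put $g_k(n,D)=a_k$ if $a_0,\ldots,a_k$ are all positive, and $g_k(n,D)=0$ otherwise. As long as they are defined, the ratios $z_k=a_k/a_{k-1}$ satisfy
\begin{equation}
\label{eq:ratios}
z_1=n,\qquad z_{k+1}=n-D/z_k\ .
\end{equation}
If $D\le n^2/4$, then all $a_k$ are positive. Otherwise
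$$a_k=D^{k/2}\,\frac{\sin (k+1)\theta}{\sin\theta}\ ,\qquad \cos\theta=\frac{n}{2\sqrt D}\ .$$
Thus, for $k\ge2$, we have $g_k(n,D)>0$ if and only if $D<\varphi_kn^2$. If $D=\varphi_kn^2$, then $a_k=0$ and the earlier coefficients are positive. The numbers $\varphi_k$ decrease to $\frac14$, starting with $\varphi_2=1$, $\varphi_3=\frac12$, $\varphi_4=\frac{3-\sqrt5}{2}$, $\varphi_5=\frac13$.

We will use the following known results.

\begin{theorem}
\label{th:known}
(a) \cite{GS,PP} One has $h_k(n,d)\ge g_k(n,d)$.

\noindent (b) \cite{An} Equality holds if $d\le n^2/4$, if $d\ge n^2/2$, or if $k\le 3$.

\noindent (c) \cite{IS3} One has $h_5(n,d)=0$ for $d\ge n^2/3$.
\end{theorem}

Fix an elliptic curve $E$. The slope of a vector bundle $F$ on $E$ is $\deg F/\rk F$. We write $\mu_{\max}(F)$ and $\mu_{\min}(F)$ for the extreme slopes in its Harder--Narasimhan filtration. The facts about such bundles that we need are collected in the Appendix.

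A {\it $d$-configuration} is a sequence $Z$ of $d$ points $(x_j,y_j)\in E\times E$ whose $2d$ coordinates are distinct. Interchanging $x_j$ and $y_j$ for all $j$ gives a configuration $Z^{op}$. A {\it very general} point of a variety is one outside a countable union of proper closed subsets.

\begin{definition}
For a vector bundle $F$ on $E$ put
\begin{equation}
\label{eq:P}
P_Z(F)=\ker\Big(H^0(F)\otimes\OO_E\longrightarrow\bigoplus_{j=1}^d F|_{x_j}\otimes\OO_{y_j}\Big)\ ,
\end{equation}
where the map evaluates a section of $F$ at $x_j$ and a function at $y_j$.
\end{definition}

This is a vector bundle of rank $\dim H^0(F)$, and the functor $P_Z$ preserves injections of sheaves. For any two bundles $F,G$ consider the evaluation map
$$\ev_{F,G}:H^0(F)\otimes H^0(G)\to\bigoplus_j F|_{x_j}\otimes G|_{y_j}\ .$$
Its kernel can be computed on either factor:
\begin{equation}
\label{eq:symmetry}
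H^0(P_Z(F)\otimes G)=\ker \ev_{F,G}=H^0(F\otimes P_{Z^{op}}(G))\ .
\end{equation}
If $\mu_{\min}(F)>1$, then $H^1(F)=0$ and the map in \eqref{eq:P} is surjective. In this case $P_Z(F)$ has rank $\deg F$ and degree $-d\rk F$. By the snake lemma, $P_Z$ is exact on short exact sequences of such bundles.

\section{Main results}

\subsection{Hilbert series of generic quadratic algebras}
For $d\ge2$ we abbreviate
$$d^+=\frac{d^2}{d-1}=d+1+\frac1{d-1}\ .$$

\begin{maintheorem}
\label{th:main}
Let $1\le d\le n^2$ and $k\ge 2$.

\noindent (a) One has $g_k(n,d)\le h_k(n,d)\le g_k(n,d-1)$. In particular, $h_k(n,d)=0$ whenever $d\ge\varphi_kn^2+1$.

\noindent (b) If $d\ge 2$ and $d^+\le\varphi_kn^2$, then $h_i(n,d)=g_i(n,d)$ for all $i\le k$.
\end{maintheorem}

The proof is in Section \ref{subsect:proof main}. Part (a) answers Problem \ref{prob:nilpotent} to within one relation.

\begin{corollary}
For all $n\ge1$ and $k\ge2$ one has
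$$\lceil\varphi_kn^2\rceil\le\delta(n,k)\le\lceil\varphi_kn^2\rceil+1\ .$$
\end{corollary}

The two parts together solve Problem \ref{prob:minimal} away from the thresholds.

\begin{corollary}
\label{cor:exceptions}
Conjecture \ref{conj:anick} holds for $(n,d)$ unless $n^2/4<d<n^2/2$ and
\begin{equation}
\label{eq:exceptional}
d-1<\varphi_kn^2<d^+
\end{equation}
for some $k$. For each $n$ there are at most $15n^{2/3}$ such values of $d$.
\end{corollary}

\begin{proof}
By Theorem \ref{th:known}(b) we may assume $n^2/4<d<n^2/2$. Let $k$ be minimal with $\varphi_kn^2\le d$, so that $k\ge4$. If \eqref{eq:exceptional} never holds, then $\varphi_kn^2\le d-1$ and $\varphi_{k-1}n^2\ge d^+$. Theorem \ref{th:main}(b) gives the conjecture in degrees below $k$. By Theorem \ref{th:main}(a), the components of degree $k$ and higher vanish.

Since $d^+\le d+2$, each $k$ gives at most three solutions $d$ of \eqref{eq:exceptional}. So the indices with $k+1<n^{2/3}$ give at most $3n^{2/3}$ values. For the other indices, the inequality $\tan x\le 2x$ on $[0,\pi/3]$ yields
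$$\varphi_kn^2-\frac{n^2}4=\frac{n^2}{4}\tan^2\frac{\pi}{k+1}\le\pi^2n^{2/3}\ .$$
These indices therefore give at most $\pi^2n^{2/3}+2$ values of $d>n^2/4$.
\end{proof}

Our second main result has no exceptional cases.

\begin{maintheorem}
\label{th:four}
One has $h_4(n,d)=g_4(n,d)$ for all $0\le d\le n^2$. In particular, $\delta(n,4)=\big\lceil\frac{3-\sqrt5}{2}\,n^2\big\rceil$ for every $n$.
\end{maintheorem}

It is proved in Section \ref{subsect:proof four}. Combining it with Theorem \ref{th:known}, we obtain the following.

\begin{corollary}
Conjecture \ref{conj:anick} holds whenever $d\ge n^2/3$.
\end{corollary}

\subsection{Near-semistability of the bundles $P_Z(F)$}
Both main theorems come from the following geometric result.

\begin{theorem}
\label{th:structure}
Let $d\ge2$, let $Z$ be a very general $d$-configuration, and let $\mu\in\QQ$ satisfy $1<\mu\le d$. Then for all but finitely many stable bundles $F$ of slope $\mu$ one of the following holds.

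\noindent (i) The bundle $P_Z(F)$ is semistable of slope $-d/\mu$.

\noindent (ii) There are positive integers $p,q,p',q'$ with $pp'-dqq'=\pm1$ such that $\mu$ lies strictly between $p/q$ and $dq'/p'$, and $P_Z(F)$ has a filtration with semistable quotients of slopes $-dq/p$ and $-p'/q'$.
\end{theorem}

The proof occupies Section \ref{subsect:proof structure}. We say that a stable bundle $F$ is {\it $Z$-regular} if (i) or (ii) holds for it.

In case (ii), the larger of the numbers $p/q$ and $dq'/p'$ is at most $d/(d-1)$ times the smaller one, because $dqq'\ge d$. Hence every $Z$-regular $F$ of slope $\mu$ satisfies
\begin{equation}
\label{eq:regular}
-\frac{d^+}{\mu}\le\mu_{\min}(P_Z(F))\le\mu_{\max}(P_Z(F))\le-\frac{d-1}{\mu}\ .
\end{equation}
Also, a rational number strictly between $p/q$ and $dq'/p'$ has denominator at least $q+p'\ge 2$. Thus {\it $P_Z(L)$ is semistable for every $Z$-regular line bundle $L$}.

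The bundles attached to our algebras will depend on $Z$, so we cannot assume that they are regular. It is therefore important that the inequalities \eqref{eq:regular} extend to all bundles.

\begin{proposition}
\label{pr:slopes}
Let $Z$ be as in Theorem \ref{th:structure}, let $F$ be any vector bundle on $E$, and let $\mu$ be a real number.

\noindent (a) If $\mu_{\max}(F)\le\mu$ and $1\le\mu<d$, then $\mu_{\max}(P_Z(F))\le-(d-1)/\mu$.

\noindent (b) If $\mu_{\min}(F)\ge\mu$ and $1<\mu\le d$, then $\mu_{\min}(P_Z(F))\ge-d^+/\mu$.
\end{proposition}

This is proved in Section \ref{subsect:proof main}. The next example shows where the extra relation comes from.

\begin{example}
\label{ex:sharp}
Let $d=m^2+1$ with $m\ge 2$. The zero divisors of sections of the bundles $L_1\boxtimes L_2$, where $\deg L_1=\deg L_2=m$, form a complete family of dimension $m^2+1$. So one of them passes through $Z$. By \eqref{eq:symmetry}, the bundle $P_Z(L_1)$ then contains $L_2^{-1}$, which has degree $-m=-(d-1)/m$. Hence Proposition \ref{pr:slopes}(a) is sharp. Moreover, $L_1$ embeds in every stable $F$ of slope $\mu>m$. So $P_Z(F)$ is never semistable for $m<\mu<d/m$, and case (ii) of Theorem \ref{th:structure} does occur.
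\end{example}

\section{Proofs of main results}

\subsection{Sheaves on an abelian surface and the proof of Theorem \ref{th:structure}}
\label{subsect:proof structure}
The plan is as follows. We assemble the bundles $P_Z(F)$ of a given slope into one bundle $\PP$ on an abelian surface. If they are unstable, then $\PP$ breaks into stable pieces for a suitable polarization. Since $Z$ is very general, these pieces must account for all the deformations of $\PP$, and this leaves only one numerical possibility.

There are countably many slopes, so we may fix $\mu=e/r$ in lowest terms. Let $M$ be the moduli space of stable bundles of rank $r$ and degree $e$ on $E$. It is an elliptic curve, and we put $Y=M\times E$.

For a nonzero torsion-free sheaf $G$ on $Y$ define $\nu(G)\in \NS(Y)_\QQ$ and $\Delta(G)\in\QQ$ by
$$\ch(G)=\rk G\cdot\big(1,\ \nu(G),\ \tfrac12\nu(G)^2-\Delta(G)\big)\ .$$
Put $\langle G,G'\rangle=-\chi(G,G')$. This is a symmetric integral pairing, and $\langle G,G\rangle$ is even. The Riemann--Roch formula reads
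\begin{equation}
\label{eq:RR}
\langle G,G'\rangle=\rk G\,\rk G'\Big(\Delta(G)+\Delta(G')-\tfrac12\big(\nu(G)-\nu(G')\big)^2\Big)\ .
\end{equation}
By Serre duality, a simple sheaf $G$ has $\dim\Ext^1(G,G)=\langle G,G\rangle+2$.

Let $\mu^h(G)$ and $\mu^v(G)$ be the slopes of $G$ on a general {\it horizontal fibre} $M\times\{y\}$ and on a general {\it vertical fibre} $\{m\}\times E$. For rational $\tau>0$, the sum $\mu_\tau=\mu^h+\tau\mu^v$ is the slope with respect to an ample class. A $\mu_\tau$-stable sheaf is torsion-free and simple, and it satisfies the Bogomolov inequality $\Delta\ge0$. See \cite{HL} for these facts.

\begin{lemma}
\label{le:wall}
Let $G$ be a $\mu_\tau$-stable sheaf whose restriction to a general vertical fibre is not semistable. Then for some $\tau'>\tau$ the sheaf $G$ has a filtration with $\mu_{\tau'}$-stable quotients $G_1,\ldots,G_l$ of equal $\mu_{\tau'}$-slope, such that the classes $\nu(G_i)$ are not all equal.

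Moreover, $\langle G_i,G_j\rangle\ge0$ for all $i,j$. Equality holds if and only if $\nu(G_i)=\nu(G_j)$ and $\Delta(G_i)=\Delta(G_j)=0$.
\end{lemma}

\begin{proof}
Let $\Sigma$ be the set of subsheaves $S\subset G$ with $0<\rk S<\rk G$ and $\mu^v(S)>\mu^v(G)$. It is not empty, since a destabilizing subsheaf on the generic vertical fibre extends to $Y$. For $S\in\Sigma$, stability of $G$ gives
$$\tau(S):=\frac{\mu^h(G)-\mu^h(S)}{\mu^v(S)-\mu^v(G)}>\tau\ .$$
The numerator and the denominator are positive multiples of $1/(\rk G)!$. The denominator is bounded above, as one sees on the generic vertical fibre. Hence $\tau(S)$ attains a minimum $\tau'>\tau$.

A subsheaf of intermediate rank which is not in $\Sigma$ has $\mu_{\tau'}$-slope strictly less than that of $G$. So $G$ is $\mu_{\tau'}$-semistable but not stable. Take a Jordan--H\"older filtration with torsion-free quotients. Its first term $G_1$ must belong to $\Sigma$, so $\nu(G_1)\ne\nu(G)$.

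Finally, $\nu(G_i)-\nu(G_j)$ is orthogonal to an ample class. The last assertion now follows from \eqref{eq:RR}, the Hodge index theorem and the Bogomolov inequality.
\end{proof}

\begin{corollary}
\label{cor:isotropic}
A $\mu_\tau$-stable sheaf $G$ with $\Delta(G)=0$ is locally free, and its restriction to a general vertical fibre is semistable.
\end{corollary}

\begin{proof}
If $G$ were not locally free, its double dual would be stable with $\Delta<0$. If the restriction were not semistable, Lemma \ref{le:wall} would give $0=\langle G,G\rangle=\sum_{i,j}\langle G_i,G_j\rangle>0$.
\end{proof}

We now construct $\PP$. A universal bundle on $E\times M$ defines an equivalence $\Psi:D^b(E)\to D^b(M)$ (Theorem \ref{th:atiyah}(d)). Hence there is an equivalence $\Psi\times \mathrm{id}:D^b(E\times E)\to D^b(Y)$, see \cite{Or}.

Let $B$ be the variety of pairs $b=(Z,\alpha)$, where $Z$ is a $d$-configuration and $\alpha=\alpha_1\boxtimes\alpha_2\in\Pic^0(E\times E)$. It is smooth and irreducible of dimension $2d+2$. Let $I_Z$ be the ideal sheaf of the $d$ points, and put
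$$\PP=\PP_b=(\Psi\times \mathrm{id})(I_Z\otimes\alpha)\ .$$

The objects $W=\Psi(\alpha_1)$ and $U_j=\Psi(\OO_{x_j})$ are vector bundles on $M$ of ranks $e$ and $r$. Their fibres at $F\in M$ are $H^0(F\otimes\alpha_1)$ and $F|_{x_j}$. As $\mu>1$, the evaluation maps $W\to U_j$ are surjective. Therefore $\PP$ is a vector bundle, given by the exact sequence
\begin{equation}
\label{eq:PP}
0\to\PP\to W\boxtimes\alpha_2\to\bigoplus_{j=1}^dU_j\boxtimes\OO_{y_j}\to0\ ,
\end{equation}
and
\begin{equation}
\label{eq:fibre}
\PP|_{\{F\}\times E}\cong P_Z(F\otimes\alpha_1)\otimes\alpha_2\ .
\end{equation}
The equivalences show that $\PP$ is simple, that $\langle\PP,\PP\rangle=2d$, and that $\chi(W,U_j)=1$. They also show that $W$ is simple, hence stable.

The restriction of $\PP$ to a general horizontal fibre is $W$. So a subsheaf $S\subset\PP$ with $0<\rk S<e$ has $\mu^h(S)\le\mu^h(\PP)-1/e^2$. It also has $\mu^v(S)\le0$, by \eqref{eq:PP}. Thus $\PP$ is $\mu_\tau$-stable for all small $\tau>0$.

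The next lemma is the only place where the generality of $Z$ is needed.

\begin{lemma}
\label{le:symplectic}
Let $b\in B$ be very general. If $\PP_b$ has a filtration with simple quotients $G_1,\ldots,G_l$, then
$$\sum_{i<j}\langle G_i,G_j\rangle\le l-1\ .$$
\end{lemma}

\begin{proof}
The moduli space of simple sheaves on $Y$ is smooth \cite{Mu2}, and it has dimension $2d+2$ at $\PP_b$. The classifying map from $B$ has finite fibres, because $\PP_b$ determines $I_Z\otimes\alpha$. So this map is \'etale at a general point, and we may identify $T_bB$ with $\Ext^1(\PP,\PP)$.

Filtrations of the sheaves $\PP_b$ with prescribed Hilbert polynomials are parametrized by a relative flag scheme of finite type over $B$. By generic smoothness and Noetherian induction, this scheme is a finite union of locally closed subvarieties, each of which is either smooth over $B$ or has non-dense image. There are countably many choices of Hilbert polynomials, so a very general $b$ avoids all the non-dense images. The given filtration then lies on a subvariety which is smooth over $B$.

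Choose a linear section of the tangent map at this point. It lifts each $\xi\in\Ext^1(\PP,\PP)$ to a self-extension of $\PP$ as a filtered sheaf. This gives classes $\xi_i\in\Ext^1(G_i,G_i)$, which depend linearly on $\xi$. The trace is additive in the filtered derived category \cite[V.3.7]{Il}. Hence for any $\xi,\xi'$ we have
$$\tr(\xi\circ\xi')=\sum_i\tr(\xi_i\circ\xi'_i)\quad\text{in } H^2(Y,\OO_Y)\ .$$
The form on the left is nondegenerate by Serre duality. Therefore the map $\xi\mapsto(\xi_i)_i$ is injective, and
$$\langle\PP,\PP\rangle+2\le\sum_i\big(\langle G_i,G_i\rangle+2\big)\ .$$
Expanding the left hand side gives the assertion.
\end{proof}

\begin{proposition}
\label{pr:wall}
Let $b$ be very general, and suppose that the restriction of $\PP$ to a general vertical fibre is not semistable. Then for some $\tau$ the bundle $\PP$ has a filtration with $d+1$ quotients, which are $\mu_\tau$-stable of equal slope and have $\Delta=0$. One quotient has a Chern character $w$, and the other $d$ have a common Chern character $u$, where $\langle u,w\rangle=1$.
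\end{proposition}

\begin{proof}
Take the quotients $G_1,\ldots,G_l$ provided by Lemma \ref{le:wall}. Join $i\ne j$ by an edge if $\langle G_i,G_j\rangle>0$. By that lemma, this graph is complete multipartite with at least two parts. Such a graph has at least $l-1$ edges, with equality only for a star. So Lemma \ref{le:symplectic} implies that the graph is a star, and that every nonzero pairing $\langle G_i,G_j\rangle$ with $i\ne j$ equals $1$.

Let $C$ be the quotient at the centre of the star. If $l\ge3$, the other quotients have $\Delta=0$ and the same $\nu$. If $l=2$, at least one of the two quotients has $\Delta=0$. Indeed, otherwise $(\rk G_i)^2\Delta(G_i)\ge1$ for both, and \eqref{eq:RR} gives
$$\langle G_1,G_2\rangle\ge\frac{\rk G_2}{\rk G_1}+\frac{\rk G_1}{\rk G_2}\ge2\ .$$
In this case we take the other quotient as the centre. In both cases the quotients other than $C$ have proportional Chern characters and the same pairing $1$ with $C$. Hence they have a common Chern character $u$.

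Let $G$ be one of them. It is locally free by Corollary \ref{cor:isotropic}, and $\nu(G)\ne\nu(C)$. A nonzero map between $\mu_\tau$-stable sheaves of equal slope is an isomorphism in codimension one. So there are no nonzero maps, in either direction, between $C$ and $G\otimes\beta$ for any $\beta\in\Pic^0(Y)$.

Thus the sheaf $N=C\otimes G^\vee$ has $H^0(N\otimes\beta)=H^2(N\otimes\beta)=0$ for all $\beta$, and $\chi(N)=-1$. Its Fourier transform \cite{Mu1} is therefore a shifted line bundle, whence $\chi(N,N)=0$. This means that $0=\Delta(N)=\Delta(C)+\Delta(G)$, so $\Delta(C)=0$.

Put $w=\ch(C)$. Then $2d=\langle\PP,\PP\rangle=2(l-1)\langle u,w\rangle$, so $l=d+1$.
\end{proof}

We can now finish the proof of Theorem \ref{th:structure}. For very general $Z$, choose $\alpha$ so that $b=(Z,\alpha)$ is very general. If $\PP$ is semistable on a general vertical fibre, then (i) holds for all but finitely many $F$, by \eqref{eq:fibre}.

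Otherwise we apply Proposition \ref{pr:wall}. By Corollary \ref{cor:isotropic}, its filtration restricts on all but finitely many vertical fibres to a filtration with semistable quotients. It remains to compute their slopes.

The two fibre classes span a unimodular hyperbolic plane in $\NS(Y)$, and this plane contains $c_1(\PP)$. Its orthogonal complement is an even negative definite lattice. Let $c$ be the component of $c_1(u)$ in the complement. Then the component of $c_1(w)$ is $-dc$. The component of $\nu(u)-\nu(w)$ in the plane is orthogonal to an ample class, so its square is at most $0$. Writing $r_u,r_w$ for the ranks, we obtain from \eqref{eq:RR}
$$1=\langle u,w\rangle\ge r_ur_w\Big(\frac1{r_u}+\frac d{r_w}\Big)^2\cdot\frac{-c^2}{2}\ge4d\cdot\frac{-c^2}{2}\ .$$
Hence $c=0$.

Identify the Chern character of a sheaf on a curve with the vector $(\rk,\deg)\in\ZZ^2$. We have shown that $u\in\ZZ^2\otimes\ZZ^2$, and the equality $\chi(u,u)=0$ says that this integer matrix has determinant zero. The classes $[W]$ and $[U]=[U_j]$ form a basis of $\ZZ^2$, since $\chi(W,U_j)=1$. So we can write
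$$u=\big(s_1[W]+s_2[U]\big)\otimes(q',-p')$$
with integers $s_1,s_2,p',q'$, where $q'>0$ and $m:=s_1e+s_2r>0$.

By \eqref{eq:PP} we have $\ch(\PP)=[W]\otimes(1,0)-d\,[U]\otimes(0,1)$. By the K\"unneth formula, the equation $\langle\ch(\PP),u\rangle=1$ becomes
\begin{equation}
\label{eq:unimodular}
s_2p'+ds_1q'=1\ .
\end{equation}
On a vertical fibre, $u$ restricts to $m(q',-p')$ and $\ch(\PP)$ restricts to $(e,-dr)$. Using \eqref{eq:unimodular}, we find that $w=\ch(\PP)-du$ restricts to
$$(e-dmq',\,-dr+dmp')=\kappa\cdot(s_2,\,ds_1)\ ,\qquad \kappa:=p'e-dq'r\ .$$
Since $w$ has positive rank, $\kappa s_2>0$.

Suppose that $p'\le0$. Then $\kappa<0$, so $s_2<0$, and $m>0$ forces $s_1>0$. The left hand side of \eqref{eq:unimodular} is then at least $d\ge2$, which is impossible. So $p'>0$.

Suppose that $s_1=0$. Then $s_2=p'=1$, and $\kappa>0$ gives $\mu>d$, contrary to our assumption. So $s_1\ne0$, and \eqref{eq:unimodular} shows that $s_2$ is nonzero and has the opposite sign.

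Put $p=|s_2|$ and $q=|s_1|$, so that $pp'-dqq'=\pm1$. The inequalities $m>0$ and $\kappa s_2>0$ now read
$$\frac pq<\mu<\frac{dq'}{p'}\quad\text{if } s_1>0\ ,\qquad\qquad \frac{dq'}{p'}<\mu<\frac pq\quad\text{if } s_1<0\ .$$
The vertical slopes of $u$ and $w$ are $-p'/q'$ and $-dq/p$. Thus (ii) holds, which completes the proof of Theorem \ref{th:structure}. \qed

\subsection{Elliptic relations and the proof of Theorem \ref{th:main}}
\label{subsect:proof main}
We first pass from regular bundles to arbitrary ones.

\begin{proof}[Proof of Proposition \ref{pr:slopes}]
(a) Choose a rational $\mu'$ with $\mu<\mu'<d$. By Lemma \ref{le:generation}, $F$ embeds in a finite sum of $Z$-regular bundles $T_i$ of slope $\mu'$. Then $P_Z(F)\subset\bigoplus_i P_Z(T_i)$, and \eqref{eq:regular} gives $\mu_{\max}(P_Z(F))\le-(d-1)/\mu'$. Now let $\mu'$ tend to $\mu$.

(b) Choose a rational $\mu'$ with $1<\mu'<\mu$. By Lemma \ref{le:generation}, $F$ is a quotient of a finite sum of $Z$-regular bundles $T_i$ of slope $\mu'$. Suppose that $P_Z(F)$ has a semistable quotient $G^\vee$ of slope less than $-d^+/\mu'$. Then $G$ is semistable of positive slope, so $H^1(G)=0$. For any bundle $T$ with $\mu_{\min}(T)>1$, the sequence \eqref{eq:P} and Serre duality therefore give
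$$\operatorname{coker}\ev_{T,G}=H^1(P_Z(T)\otimes G)=\Hom(P_Z(T),G^\vee)^*\ .$$
This space vanishes for $T=T_i$, by \eqref{eq:regular}. So all the maps $\ev_{T_i,G}$ are surjective, and hence so is $\ev_{F,G}$. This contradicts $\Hom(P_Z(F),G^\vee)\ne0$. Thus $\mu_{\min}(P_Z(F))\ge-d^+/\mu'$, and we let $\mu'$ tend to $\mu$.
\end{proof}

Next we attach an algebra to a $d$-configuration $Z$ and a line bundle $L$ of degree $n$. Put $V=H^0(L)^*$. Evaluation at a point $x\in E$ is a vector $\epsilon_x\in V$, defined up to a scalar. Let $A=A(Z,L)$ be the quotient of $T(V)$ by the $d$ relations
$$\epsilon_{x_j}\otimes\epsilon_{y_j}\ ,\qquad j=1,\ldots,d\ .$$
Define vector bundles on $E$ by
$$F_1=L\ ,\qquad F_{k+1}=P_Z(F_k)\otimes L\ ,\qquad K=P_{Z^{op}}(L)\ .$$

\begin{lemma}
\label{le:transfer}
For all $k\ge1$ one has
$$\rk F_k=\dim A_{k-1}\ ,\qquad H^0(F_k)=A_k^*\ ,\qquad H^0(F_k\otimes K)=A_{k+1}^*\ .$$
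\end{lemma}

\begin{proof}
We show by induction that $F_k$ is a subsheaf of $A_{k-1}^*\otimes L$, that the two sheaves agree outside the points $y_j$, and that $H^0(F_k)$ is the subspace $A_k^*$ of $A_{k-1}^*\otimes V^*$. This is clear for $k=1$.

Assume it for $k$. No $x_j$ is among the points $y_i$, so $F_k|_{x_j}=A_{k-1}^*\otimes L|_{x_j}$. Evaluation of sections of $F_k$ at $x_j$ is thus contraction of the last tensor factor with $\epsilon_{x_j}$. By \eqref{eq:P}, $F_{k+1}$ is a subsheaf of $A_k^*\otimes L$ which agrees with it outside the $y_j$. Its sections are the elements of $A_k^*\otimes V^*$ killed by all the $\epsilon_{x_j}\otimes\epsilon_{y_j}$ acting on the last two factors. By \eqref{eq:intersection}, they form the space $A_{k+1}^*$.

This proves the first two equalities. The third follows from \eqref{eq:symmetry}.
\end{proof}

We turn to Theorem \ref{th:main}. Note that $n^2/4\ge n-1$, so every integer greater than $n^2/4$ is at least $n$.

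\smallskip

{\it Part (a).} The lower bound is Theorem \ref{th:known}(a). If $d-1\le n^2/4$, the upper bound follows from $h_k(n,d)\le h_k(n,d-1)$ and Theorem \ref{th:known}(b). So assume $d-1>n^2/4$. Then $d-1\ge n\ge2$.

Take $Z$ very general, and let $Z'$ be $Z$ with one point removed. Take $L$ regular for both $Z^{op}$ and $(Z')^{op}$. Then $K$ and $K'=P_{(Z')^{op}}(L)$ are semistable of rank $n$ and degrees $-d$ and $-(d-1)$. Moreover, $K\subset K'$.

Let $a_k$ and $z_k$ be the sequences of Section \ref{sect:definitions} for $D=d-1$. We claim that
\begin{equation}
\label{eq:upper}
\mu_{\max}(F_k)\le z_k\qquad\text{whenever } a_0,\ldots,a_k>0\ .
\end{equation}
This holds for $k=1$. If it holds for $k$ and $a_{k+1}>0$, then \eqref{eq:ratios} gives $1\le(d-1)/n<z_k\le n<d$. By Proposition \ref{pr:slopes}(a),
$$\mu_{\max}(F_{k+1})\le n-(d-1)/z_k=z_{k+1}\ ,$$
and the claim follows.

Now let $a_0,\ldots,a_k>0$. Let $G$ be a Harder--Narasimhan quotient of $F_k$, of slope $\gamma\le z_k$. If $\gamma<d/n$, then $G\otimes K$ is semistable of negative slope and has no sections. If $\gamma\ge d/n$, then $G\otimes K'$ is semistable of positive slope, and
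$$\dim H^0(G\otimes K)\le\dim H^0(G\otimes K')=(n\gamma-d+1)\rk G\ .$$
Summing over the quotients and using Lemma \ref{le:transfer}, we get
$$\dim A_{k+1}\le\max(0,\,nz_k-d+1)\cdot\dim A_{k-1}\ .$$
Since $(nz_k-d+1)a_{k-1}=a_{k+1}$, induction on $k$ gives $\dim A_{k+1}\le\max(0,a_{k+1})$. Once this bound is zero, all higher components of $A$ vanish as well. Hence $\dim A_k\le g_k(n,d-1)$ for every $k$.

\smallskip

{\it Part (b).} By Theorem \ref{th:known}(b) we may assume $d>n^2/4$, so that $d\ge n\ge2$. Take $Z$ very general and $L$ regular for $Z^{op}$. Then $K$ is semistable of rank $n$ and degree $-d$.

This time let $z_i$ be the sequence \eqref{eq:ratios} for $D=d^+$. The hypothesis $d^+\le\varphi_kn^2$ gives $z_1,\ldots,z_{k-1}>0$ and $z_k\ge0$. Therefore
$$1\le\frac dn<\frac{d^+}n\le z_i\le n\le d\qquad(1\le i\le k-1)\ .$$
By Proposition \ref{pr:slopes}(b) and induction, $\mu_{\min}(F_i)\ge z_i$ for $i\le k-1$. For these $i$, all Harder--Narasimhan slopes of $F_i$ and of $F_i\otimes K$ are positive. Lemma \ref{le:transfer} then gives $\dim A_i=\deg F_i$ and
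$$\dim A_{i+1}=\deg(F_i\otimes K)=n\dim A_i-d\dim A_{i-1}\ .$$
Thus $\dim A_i=a_i(d)=g_i(n,d)$ for all $i\le k$. Together with Theorem \ref{th:known}(a), this completes the proof of Theorem \ref{th:main}. \qed

\subsection{Farey intervals and the proof of Theorem \ref{th:four}}
\label{subsect:proof four}
A {\it Farey interval} is a closed interval with endpoints $a/b$ and $a'/b'$, where $a,b,a',b'$ are positive integers and $ab'-a'b=\pm1$. A rational number in its interior has denominator at least $b+b'$. It follows that two Farey intervals whose interiors meet are nested, for otherwise each would have an endpoint in the interior of the other.

By Theorem \ref{th:known}(b) we may assume $n^2/4<d<n^2/2$, so that $d\ge n\ge3$. Put $\lambda=n-d/n$. Then $1<\lambda<d$, and
$$g_4(n,d)=\max(0,a_4)\ ,\qquad a_4=(n^2-d)^2-dn^2=n^2(\lambda^2-d)\ .$$
Here $a_4\ne0$, because the roots of $x^2-3x+1$ are irrational.

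\begin{lemma}
\label{le:pell}
Let $p,q,p',q'$ be positive integers with $pp'-dqq'=\pm1$, and let $\lambda$ lie strictly between $p/q$ and $dq'/p'$. Then the numbers $\lambda-p'/q'$ and $\lambda-dq/p$ are nonzero and have the same sign as $a_4$.
\end{lemma}

\begin{proof}
Let $I$ be the Farey interval with endpoints $p/q$ and $dq'/p'$. Let $I'$ be the Farey interval with endpoints $p'/q'$ and $dq/p$. The involution $x\mapsto d/x$ interchanges $I$ and $I'$. So $d/\lambda\in I'$, and $\lambda-d/\lambda$ has the sign of $a_4$. It therefore suffices to prove that $\lambda\notin I'$.

Suppose that $\lambda\in I'$. Then the interiors of $I$ and $I'$ meet, so the intervals are nested. Since the involution interchanges them, $I=I'$. The involution is decreasing, so it swaps the endpoints of $I$, that is, $p/q=p'/q'$. Hence $p=p'$ and $q=q'$, and $\varepsilon:=p^2-dq^2$ equals $\pm1$.

The denominator of $\lambda$ divides $n$, so $n\ge p+q$. If $q\ge2$, then $p^2\ge4d-1\ge n^2$, a contradiction. So $q=1$. Now $4p^2\ge4d-4>n^2-4\ge(n-1)^2$, whence $2p\ge n$.

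The number $\lambda$ lies strictly between $p$ and $d/p=p-\varepsilon/p$. Thus the integer $n(\lambda-p)$ has the sign of $-\varepsilon$, and its absolute value is less than $n/p\le2$. So it equals $-\varepsilon$. Substituting $d=p^2-\varepsilon$, we obtain
$$n^2-np-p^2=-2\varepsilon\ ,\qquad\text{that is,}\qquad(2n-p)^2-5p^2=\pm8\ .$$
This is impossible modulo $5$.
\end{proof}

Choose $Z$ very general and $L$ regular for $Z$, so that $P_Z(L)$ is semistable of slope $-d/n$. For $c\in E$, let $Z_c$ consist of the points $(x_j,y_j+c)$. The functor $P_{Z_c}$ is $P_Z$ followed by a translation. Hence $Z_c$ and $Z$ have the same regular bundles. Also, $P_{Z_c^{op}}(L)$ is obtained by applying $P_{Z^{op}}$ to a translate of $L$.

The translates of a stable bundle of nonzero degree lie in a given finite set for only finitely many $c$, as one sees by taking determinants. We apply this to $L$ and to the stable factors of $P_Z(L)$. It follows that, for all but finitely many $c$, the sequence $Z_c$ is a configuration with the following two properties.

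\begin{itemize}
\item The bundle $K=P_{Z_c^{op}}(L)$ is semistable.
\item The semistable bundle $F_2=P_{Z_c}(L)\otimes L$ has a filtration whose quotients are $Z_c$-regular stable bundles of slope $\lambda$.
\end{itemize}

Let $A=A(Z_c,L)$. By Lemma \ref{le:transfer},
$$A_4^*=H^0(F_3\otimes K)=H^0\big(P_{Z_c}(F_2)\otimes L\otimes K\big)\ .$$
The bundle $L\otimes K$ is semistable of rank $n$ and slope $\lambda$. The bundle $P_{Z_c}(F_2)$ has rank $n^2-d$ and degree $-dn$. So their tensor product has degree $a_4$.

The functor $P_{Z_c}$ is exact on the filtration of $F_2$. By Theorem \ref{th:structure}, the tensor product therefore has a filtration with semistable quotients, whose slopes are of the form
$$\lambda-d/\lambda\ ,\qquad\lambda-p'/q'\ ,\qquad\lambda-dq/p\ ,$$
with $p,q,p',q'$ as in Lemma \ref{le:pell}. All these slopes are nonzero and have the sign of $a_4$. Hence $\dim A_4=\max(0,a_4)$, which completes the proof of Theorem \ref{th:four}. \qed

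\section{Appendix: Vector bundles on an elliptic curve}

Parts (a)--(c) of the following theorem are standard consequences of Atiyah's classification \cite{At}. For part (d) see \cite{Br}.

\begin{theorem}
\label{th:atiyah}
Let $E$ be a complex elliptic curve.

\noindent (a) A semistable bundle $F$ of negative slope has $H^0(F)=0$. One of positive slope has $H^1(F)=0$ and $\dim H^0(F)=\deg F$. One of slope greater than $1$ is generated by its sections.

\noindent (b) The tensor product of two semistable bundles is semistable.

\noindent (c) A bundle is stable if and only if it is simple. If $e/r$ is in lowest terms, then the stable bundles of slope $e/r$ have rank $r$ and degree $e$, and the determinant identifies their moduli space $M$ with $\Pic^e(E)$.

\noindent (d) There is a universal bundle on $E\times M$, and the integral transform with this kernel is an equivalence $D^b(E)\to D^b(M)$.
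\end{theorem}

It remains to prove the generation statement used in Section \ref{subsect:proof main}.

\begin{lemma}
\label{le:generation}
Let $\TT$ be an infinite set of pairwise non-isomorphic stable bundles of slope $\mu$, and let $F$ be a vector bundle on $E$.

\noindent (a) If $\mu_{\min}(F)>\mu$, then $F$ is a quotient of a finite direct sum of members of $\TT$.

\noindent (b) If $\mu_{\max}(F)<\mu$, then $F$ embeds in such a sum.
\end{lemma}

\begin{proof}
Let $F_0\subset F$ be the sum of the images of all maps from members of $\TT$, and put $Q=F/F_0$. The sheaf $F_0$ is a quotient of a finite sum of members of $\TT$, so all its Harder--Narasimhan slopes are at least $\mu$. Hence $\Ext^1(T,F_0)=\Hom(F_0,T)^*$ vanishes for all but finitely many $T\in\TT$.

For such $T$, the map $\Hom(T,F)\to\Hom(T,Q)$ is surjective. It is also zero, by the definition of $F_0$. So $\Hom(T,Q)=0$ and $\chi(T,Q)\le0$. On the other hand, a nonzero quotient $Q$ of $F$ has $\deg Q>\mu\rk Q$, which means that $\chi(T,Q)>0$. Therefore $Q=0$, and (a) follows. Part (b) is obtained by applying (a) to the dual bundles.
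\end{proof}

\end{document}
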